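\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mul}{mul}
\DeclareMathOperator{\diag}{diag}
\newcommand{\C}{\mathbb C}
\newcommand{\LL}{\mathbb L}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\D}{\mathcal D}

\title{L'H\^opital Valuations and Ghys's Conjecture in Dimension Four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove Ghys's conjecture in dimension at most four: the second jet of a complete, or just semicomplete, holomorphic vector field cannot vanish at an isolated zero. The proof rests on a valuative Camacho--Sad theorem, valid in every dimension. An isolated zero of multiplicity $\mu$ has, up to translation of time, either exactly $\mu-1$ or infinitely many trajectories given by series in powers and iterated logarithms. Each of them defines a L'H\^opital valuation.
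\end{abstract}
\maketitle
\setcounter{section}{-1}

\section{Introduction}

Our aim is to show that L'H\^opital valuations can take the place of separatrices in any dimension, and to use them on a question of Ghys. A holomorphic vector field is \emph{semicomplete} if its solutions are single-valued: a solution continued along a closed path of complex time returns to its starting point \cite{Re}. Complete vector fields, such as those on compact manifolds, are semicomplete, and so are their restrictions to open sets. Ghys's conjecture says that the second jet of such a field does not vanish at an isolated zero.

Rebelo \cite{Re} proved this in dimension two by restricting the field to a separatrix, which exists by the theorem of Camacho and Sad \cite{CS}. From dimension three on there may be no separatrix \cite{GML}. Rebelo and Reis \cite{RR1} proved the conjecture for compact threefolds carrying at least two independent vector fields. The general case, even in dimension three, is presented as open in their survey \cite{RR2}. Our main result is Theorem \ref{ghys}:

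\begin{theorem*}
A semicomplete holomorphic vector field on a complex manifold of dimension at most four has non-zero second jet at each of its isolated zeros.
\end{theorem*}

Following Rosenlicht \cite{Ro}, Fortuny Ayuso \cite{F} calls a valuation $\nu$ a \emph{L'H\^opital valuation} for a vector field $X$ if $\nu(a/b-Xa/Xb)>0$ whenever $\nu(a)\ge\nu(b)>0$ and $Xb\neq0$. He classified these valuations in the plane, proposed them as a tool in higher dimension, and suggested a link with Stokes lines. Theorem \ref{count} shows that every isolated singularity with degenerate linear part has such a valuation, on some invariant subvariety, and counts the formal trajectories from which they arise. No reduction of singularities is used. For the plane, a Newton polygon approach to separatrices is due to J.~Cano \cite{Ca}.

Section 1 recalls the Newton degree of a scalar differential equation, from the work of van der Hoeven \cite{vdH} and of Aschenbrenner, van den Dries and van der Hoeven \cite{ADH}. Passing from a system to a scalar equation creates spurious solutions. In Sections 2 and 3 we cancel them with an alternating product of discriminants. Section 4 shows that a formal trajectory with few Stokes lines yields a multivalued solution. In dimension four some trajectories may have too many Stokes lines for this. Section 5 proves that there are at most $\mu-2$ of those, one fewer than the count provides. The conjecture is not settled here in dimension five or more.

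\section{Logarithmic series and Newton degrees}

Put $\ell_0=t$ and $\ell_{j+1}=\log\ell_j$. A \emph{monomial} is a finite product $\ell_0^{r_0}\cdots\ell_p^{r_p}$ with real exponents. Monomials are ordered by their growth $\prec$ as $t\to+\infty$. A formal sum of monomials with complex coefficients is \emph{grid-based} if its support lies in a set $\n\,\m_1^{\mathbb N}\cdots\m_q^{\mathbb N}$ with all $\m_i\prec1$. These sums form a differential field $\LL_0$ for $'=d/dt$. The dominant monomial defines a valuation $\nu$ and the relations $\prec,\preccurlyeq,\sim$.

If $\ell_0^{r_0}\cdots\ell_p^{r_p}$ is the dominant monomial of $a$, put $\ord a=-r_0$. This is a valuation of rank one. The order of a vector or a matrix is the least order of an entry. Let $\LL$ be the completion of $\LL_0$, let $\LL^+=\{a:\ord a>0\}$, and let $\theta=t\,d/dt$. Then
\[
\ord\theta a\ge\ord a,\qquad \theta a\sim-(\ord a)\,a\quad\text{if }a\ne0\text{ and }\ord a\ne0 .
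\]
Power series can be evaluated at elements of $\LL^+$. For $c\in\C$, the \emph{translation} $a(t+c)=\sum a^{(j)}c^j/j!$ is an automorphism of $\LL$.

The \emph{closed} and \emph{open balls} of center $a$ and radius a monomial $\m$ are $B[a,\m]=\{y:y-a\preccurlyeq\m\}$ and $B(a,\m)=\{y:y-a\prec\m\}$. The first is the disjoint union of the balls $B(a+c\m,\m)$, $c\in\C$, which we call its \emph{classes}.

\begin{definition}
A \emph{degree function} on a ball $B_*$ assigns an integer $\delta\geq 0$ to each ball and each point contained in $B_*$, so that:
\begin{enumerate}
\item $\delta$ is monotone under inclusion.
\item $\delta(B(a,\m))=\delta(a)+\sum_{\n\prec\m}\bigl(\delta(B[a,\n])-\delta(B(a,\n))\bigr)$, with finitely many non-zero terms.
\item If $B_c$ are the classes of a closed ball $B$, then $\delta(B_c)$ has the same value $w$ for all but finitely many $c$, and $\delta(B)=w+\sum_c(\delta(B_c)-w)$.
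\item A chain of balls on which $\delta\ge1$ has non-empty intersection.
\end{enumerate}
\end{definition}

Let $P\neq0$ be a differential polynomial in one unknown over $\LL$. Write $P(a+\m Y)$ in terms of the derivation $\ell_0\cdots\ell_p\,d/dt$ and keep its dominant part. For large $p$ this is a fixed polynomial $A(Y)(Y')^w$ with $A\in\C[Y]$, the \emph{Newton polynomial}. Put
\[
\delta_P(B[a,\m])=w+\deg A,\qquad \delta_P(B(a,\m))=w+\mul_0A,\qquad \delta_P(a)=\mul_aP,
\]
where $\mul_aP$ is the least degree of a term of $P(a+Y)$. We need the following known results.

\begin{theorem*}[\cite{ADH,vdH}]
The field $\LL$ is algebraically closed, its constants are $\C$, and $\nu$ satisfies L'H\^opital's condition for $d/dt$. Linear differential operators over $\LL$ split into factors of order one. Newton polynomials have the form stated above, and $\delta_P$ is a degree function on every ball.
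\end{theorem*}

In the language of \cite{ADH}, these are properties of algebraically closed, $\omega$-free, newtonian differential-valued fields of $H$-type. See \S11.2 and \S\S13.1--13.5 there for Newton polynomials and (1)--(3), \S11.4 and \S14.5 for (4), and \S14.5 for the splitting.

To see that $\LL$ is such a field, let $H$ consist of the real series in $\LL_0$. It is a union of grounded subfields, hence $\omega$-free. It is also the intersection of the fields $\mathbb T_{\log}$ and $\mathbb T_{\rm g}$ of logarithmic and of grid-based transseries. The first is a newtonian immediate extension of $H$, and the second is differentially algebraically closed in the field of all transseries \cite[15.0.1, 16.0.3]{ADH}. So $H$ is newtonian. Both properties pass to $\LL_0=H[i]$ and to its completion \cite[\S\S11.7, 14.1, 14.5]{ADH}.

\begin{lemma}\label{series}
Let $P\in\C\{u,Y_0,\dots,Y_k\}$ be such that $P(0,Y_0,0,\dots,0)$ vanishes to finite order $e$. Regard $P$ as the function $P(1/t,Y,Y',\dots,Y^{(k)})$. If $\varepsilon>0$ and $e\varepsilon<1$, there is a degree function $\delta_P$ on $B_*=B[0,t^{-\varepsilon}]$ with $\delta_P(a)=\mul_aP$ and $\delta_P(B_*)=e$.
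\end{lemma}
\begin{proof}
For $a,\m\in B_*$, expand $P(a+\m Y)$ in the variables $t^j\m^{-1}(\m Y)^{(j)}$. The coefficient of $Y^e$ has order $e\ord\m$. Passing to the derivatives of $Y$ for $\ell_0\cdots\ell_p\,d/dt$ is a linear substitution which, like its inverse, has order $\ge0$. So changes of the coefficients of order greater than $e\ord\m$ do not affect the dominant part.

Replacing $P$ by its Taylor polynomial of degree $N$ is a change of order greater than $N\varepsilon$. We define $\delta_P$ on balls by taking $N$ large. One $N$ serves for all balls whose radii have bounded order. For fixed $a$ and large $\ord\m$, the lowest homogeneous part of $P(a+\m Y)$ dominates, and the degree is $\mul_aP$. This gives (1)--(3), and (4) for chains whose radii have bounded order. The other chains have a common point because $\LL$ is complete.

On $B_*$, the terms involving $u$ or some $Y_j$ with $j\geq1$ have order at least $1$. Hence the Newton polynomial is a multiple of $Y^e$.
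\end{proof}

\begin{lemma}\label{vanish}
If an integer combination $\delta$ of degree functions $\delta_1,\dots,\delta_r$ vanishes at every point of $B_*$, then $\delta(B_*)=0$.
\end{lemma}
\begin{proof}
Suppose not. Among the balls with $\delta\ne0$ choose one, $B$, with least $\sum\delta_i$. On each ball in $B$ with $\delta\neq 0$, all the $\delta_i$ then have the same values as on $B$. Take a maximal chain of such balls. By (4) they have a common point $a$.

As $\delta(a)=0$, property (2) gives a largest ball $B[a,\n]\subset B$ such that $\delta_i(B[a,\n])>\delta_i(B(a,\n))$ for some $i$. The $\delta_i$ have the same values on $B[a,\n]$ as on $B$, and $B[a,\n]$ lies in every member of the chain. By (3), one of its classes has $\delta\ne0$. This contradicts maximality.
\end{proof}

\section{An index for functions along a vector field}

Let $K$ be a differential field of characteristic zero. Let $\D$ be the derivation of $K[[\xi_1,\dots,\xi_n]]$ which differentiates the coefficients and sends $\xi$ to a given $Z\in K[[\xi]]^n$. For a series $F$ with $F(0)=0$, put $F_j=\D^jF$ and
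\[
e_k=\dim_K K[[\xi]]\Big/\Bigl(F_1,\dots,F_k,\ \text{minors of size $k+1$ of }\frac{\partial(F_0,\dots,F_k)}{\partial\xi}\Bigr)
\]
for $0\le k\le n$. There are no minors when $k=n$.

\begin{definition}
If all the $e_k$ are finite, the \emph{index} is $I(\D,F)=\sum_{k=0}^n(-1)^{n-k}e_k$.
\end{definition}

Consider first a holomorphic vector field $\D$ and a holomorphic $F$, with $K=\C$. For a $p$-tuple $G$ defining an isolated complete intersection singularity (ICIS) at $0$, let $\chi(G)$ be the Euler characteristic of its Milnor fibre. Put $\chi(G)=1$ if $p=0$, and $\chi(G)=0$ if $p=n+1$ or $G(0)\neq0$.

If $e_k$ is finite, each of the tuples $(F_1,\dots,F_k)$ and $(F_0,\dots,F_k)$ is an ICIS or falls under these conventions. The L\^e--Greuel formula \cite[Ch.~5]{Lo} reads
\begin{equation}\label{LG}
(-1)^{n-k}e_k=\chi(F_1,\dots,F_k)-\chi(F_0,\dots,F_k).
\end{equation}

\begin{lemma}\label{index}
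Let $X$ be a holomorphic vector field on $(\C^n,0)$ and $F$ a holomorphic germ for which $I(X,F)$ is defined.
\begin{enumerate}
\item If $X(0)\ne0$, then $I(X,F)=0$.
\item If $0$ is an isolated zero of multiplicity $\mu=\dim\C\{x\}/(X_1,\dots,X_n)$, then $I(X,F)=\mu$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Take coordinates $(s,v)$ with $X=\partial/\partial s$. The order $m$ of $F(s,0)$ is finite because $e_n$ is. We claim that
\begin{equation}\label{box}
\sum_{k=0}^{n-1}\chi(F_0,\dots,F_k)=m .
\end{equation}
On $\{F=0\}$ the function $|v|^2$ vanishes only at the origin. So $U=\{|s|<r,\ |v|\le\rho\}$, with $\rho\ll r\ll1$, can be used to define all these Milnor fibres \cite[Ch.~2]{Lo}.

Add to $F$ a small generic polynomial in $s$ of degree $n$, obtaining $\widetilde F$. By Sard's theorem, $V_k=U\cap\{\widetilde F=\dots=\partial_s^k\widetilde F=0\}$ is a Milnor fibre of $(F_0,\dots,F_k)$ for $k<\min(m,n)$, and is empty otherwise. A point lies in as many of the $V_k$ as its multiplicity as a root of $\widetilde F(\cdot,v)$. These multiplicities add up to $m$ over each $v$. Integration with respect to the Euler characteristic over the ball $|v|\le\rho$ gives \eqref{box}.

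Apply \eqref{box} to $F$ and to $F_1$. By \eqref{LG}, $I=1+(m-1)-m=0$.

(2) The ideal defining $e_k$ is given by $k$ equations on a determinantal locus of the expected codimension. Such loci are Cohen--Macaulay. So under a small deformation of $X$ and $F$, the number $e_k$ is the sum of the corresponding numbers for $F-F(z)$ at the nearby points $z$.

Deform so that $X$ has $\mu$ simple zeros with distinct eigenvalues, and $dF$ is a cyclic covector for the linear part at each of them. At these zeros $e_n=1$ and $e_k=0$ for $k<n$. The other points contribute nothing, by (1).
\end{proof}

Part (1) remains true when the coefficients are not constant.

\begin{lemma}\label{regular}
For any $K$, if $Z(0)\ne0$ and $I(\D,F)$ is defined, then $I(\D,F)=0$.
\end{lemma}
\begin{proof}
The $e_k$ depend on finite jets, so we may assume that $Z$ and $F$ are polynomials and that $K$ is finitely generated over $\mathbb Q$ as a differential field. By Seidenberg's embedding theorem \cite{Se}, $K$ is then a field of meromorphic functions of a variable $t$ on a disc. Now $\D=\partial/\partial t+Z$ is a vector field in the variables $(t,\xi)$, and it is not tangent to the axis $L=\{\xi=0\}$. The $e_k$ can be computed on the slice $\{t=t_0\}$ at a general point $o=(t_0,0)$ of $L$, where \eqref{LG} applies.

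Near $o$ choose a function $\tau$ with $\D\tau=0$ and $\tau=t$ on $L$. The field $\D$ is tangent to the slice $\{\tau=t_0\}$ and does not vanish. By Lemma \ref{index}(1), it suffices to show that each tuple $G$ in \eqref{LG} which vanishes on $L$ and has $1\le p\le n$ components defines an ICIS with the same $\chi$ on both slices.

Let $V=\{G=0\}$. If $p=n$, both numbers are the multiplicity of the complete intersection $V$ along $L$. Let $p<n$. As $o$ is general, near $o$ the map $G$ is a submersion on $V\setminus L$, and $(V\setminus L,L)$ satisfies Whitney's conditions. In the product with a line of coordinate $c$, the hypersurface $(1-c)t+c\tau=t_0$ is transverse to $L\times\C$. It therefore cuts $V\times\C$ in a family of ICIS which is Whitney equisingular along $\{o\}\times\C$. The Milnor number is constant in such a family \cite{Ga}. Compare $c=0$ with $c=1$.
\end{proof}

\section{Valuations and vector fields in dimension $n$}

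From now on $X$ is a holomorphic vector field on $(\C^n,0)$ with an isolated zero of multiplicity $\mu$.

\begin{definition}
A \emph{formal solution} of $X$ is a vector $\varphi\in(\LL^+)^n$ with $\varphi'=X(\varphi)$. If $\varphi\ne0$, it is a \emph{formal trajectory}. Two formal trajectories are \emph{equivalent} if they differ by a translation of $t$.
\end{definition}

For a formal trajectory, the kernel of $g\mapsto g(\varphi)$ is an $X$-invariant prime ideal of $\C\{x\}$, different from the maximal ideal. Since $(Xg)(\varphi)=g(\varphi)'$, the formula $\nu_\varphi(g)=\nu(g(\varphi))$ defines a L'H\^opital valuation on the corresponding subvariety, centered at the origin.

\subsection{The key lemma}
Let $D=X-u^2\partial/\partial u$, where $u$ stands for $1/t$. For $f\in\C\{u,x\}$ vanishing at the origin, put $f_j=D^jf$. Call $f$ \emph{admissible} if $I(X,f(0,\cdot))$ is defined. Call it \emph{cyclic} at a formal solution $\varphi$ if
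\[
W_f=\det\frac{\partial(f_0,\dots,f_{n-1})}{\partial x}
\]
does not vanish at $(1/t,\varphi)$.

Let $f$ be admissible. For $0\le k\le n$, let $R_k$ be the quotient of $\C\{u,x\}$ by the minors of size $k+1$ of $\partial(f_0,\dots,f_k)/\partial x$. The ring $R_k/(u,f_1,\dots,f_k)$ is finite dimensional. So $R_k$ is zero or Cohen--Macaulay of dimension $k+1$, and it is a finite module over $\C\{u,Y_0,\dots,Y_k\}$ by $Y_j\mapsto f_j$. It therefore has a square presentation matrix.

Let $P_k$ be the determinant of this matrix, with $P_k=1$ if $R_k=0$. Thus $P_n=0$ is the scalar equation satisfied by $f$ along solutions, and the other $P_k$ are discriminants. The series $P_k(0,Y_0,0,\dots,0)$ vanishes to order $e_k$, computed for $X$ and $f(0,\cdot)$. By Lemmas \ref{series} and \ref{index},
\begin{equation}\label{total}
\sum_{k=0}^n(-1)^{n-k}\delta_{P_k}(B_*)=\mu\qquad\text{for }B_*=B[0,t^{-\varepsilon}],\ \varepsilon\text{ small}.
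\end{equation}

\begin{lemma}\label{key}
Let $a\in\LL^+$, and suppose that $f$ is cyclic at every formal solution $\varphi$ with $f(1/t,\varphi)=a$. Then the number of these solutions is
\[
\sum_{k=0}^n(-1)^{n-k}\mul_aP_k .
\]
\end{lemma}
\begin{proof}
For $x\in(\LL^+)^n$ with $f(1/t,x)=a$, put $F^x=f(1/t,x+\xi)-a\in\LL[[\xi]]$. Let $\D_x$ be the derivation of Section 2 with $Z=X(x+\xi)-x'$. Then
\[
\D_x^jF^x=f_j(1/t,x+\xi)-a^{(j)},
\]
and $Z(0)=0$ if and only if $x$ is a formal solution.

Choose $w\in\LL\setminus\{0\}$ at which the lowest homogeneous part of each $P_k(a+Y)$ is non-zero. This is possible because a non-zero differential polynomial does not vanish on all of $\LL$. Substitute $u=1/t$ and $Y_j=a^{(j)}+\lambda w^{(j)}$. The order of $P_k$ in $\lambda$ is then $\mul_aP_k$, and it is also the length of $R_k\otimes\LL[[\lambda]]$.

By Weierstrass division, and as $\LL$ is algebraically closed, this algebra is the product of the local rings of the system
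\[
\text{minors}=0,\qquad f_j=a^{(j)}+\lambda w^{(j)}\quad(0\le j\le k)
\]
at its finitely many solutions $x\in(\LL^+)^n$, $\lambda=0$. Eliminating $\lambda=F^x/w$ leaves the minors and the equations $\D_x^j(F^x/w)=0$ for $1\le j\le k$. Dividing $F^x$ by $w$ does not change the ideal of minors. Hence
\[
\sum_k(-1)^{n-k}\mul_aP_k=\sum_x I(\D_x,F^x/w).
\]
By Lemma \ref{regular}, only the formal solutions contribute. They are finite in number, since each has $e_n\geq1$.

At a formal solution, cyclicity gives $e_k=0$ for $k<n$. It also shows that the linear parts of $\D_x^jF^x$, $0\le j\le n$, satisfy just one linear relation, with coefficients $c_j$ say. Then $e_n=1$ provided $\sum c_jw^{(j)}\ne0$. We may impose these finitely many conditions on $w$ too, and each solution contributes $1$.
\end{proof}

\begin{lemma}\label{generic}
Given formal trajectories $\varphi^1,\dots,\varphi^r$, there is an admissible $f$ with $f(u,0)=0$ which is cyclic at $0$ and at all translates of the $\varphi^i$. It can be chosen so that, for some $\eta_i\ne0$,
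\begin{equation}\label{transl}
f(1/t,\varphi^i(t+c))-f(1/t,\varphi^i(t))\sim c\,\eta_i\qquad(c\in\C\setminus\{0\}).
\end{equation}
\end{lemma}
\begin{proof}
Let $E$ be the space of polynomials in $x$ of degree at most $n+1$ which vanish at $0$. It realizes every $n$-jet at every point other than $0$. So $(g,x)\mapsto(g,Xg,\dots,X^ng)(x)$ is a submersion for small $x\ne0$.

By Sard's theorem, for almost all $g\in E$ and all $k\le n$, the maps $(Xg,\dots,X^kg)$ and $(g,\dots,X^kg)$ are submersions along their zero sets, away from $0$. Near $0$, the only critical value of $g$ on the first of these zero sets is $0$. Hence $I(X,g)$ is defined.

The value $W_g(\varphi^i)$ is a polynomial function of $g$. It is non-zero on $E\otimes\LL$: as $\varphi^i\neq0$ and $X(\varphi^i)\ne0$, we can take formal coordinates at $\varphi^i$ with $X=\partial/\partial s$ and prescribe the jet $s^n+\sum_{j=1}^{n-1}v_js^{j-1}$. So for almost all $g\in E$ we also have $W_g(\varphi^i)\ne0$ and $g(\varphi^i)\ne0$.

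Put $f=g+\sum_ju^{Nj}x_j$ with $N\ge n$ large. Translations preserve orders, so $f$ is cyclic at all translates of the $\varphi^i$, and \eqref{transl} holds with $\eta_i=g(\varphi^i)'$.

Finally, up to a non-zero factor, $W_f(1/t,0)$ is the Wronskian of the functions $d_xf(1/t,0)\,v(t)$, where $v$ runs over a basis of solutions of $v'=dX(0)v$. Each $v$ is a sum of exponentials times polynomials of degree less than $n\le N$. So such a function vanishes only if $v=0$, and the Wronskian is non-zero.
\end{proof}

\subsection{Counting trajectories}

\begin{theorem}\label{count}
The number of equivalence classes of formal trajectories of $X$ is either $\mu-1$ or infinite.
\end{theorem}
\begin{proof}
Suppose there are $r\ge0$ classes, represented by $\varphi^1,\dots,\varphi^r$. Take $f$ from Lemma \ref{generic}, and put $T_i=\{f(1/t,\varphi^i(t+c)):c\in\C\}$. By \eqref{transl}, $T_i$ consists of one point from each class of a closed ball $B_i$. Choose $\varepsilon$ so small that \eqref{total} holds and all $B_i\subset B_*$.

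Let $\delta_i$ be $1$ on the balls and points which meet $T_i$, and $0$ on the others. A ball which meets $T_i$ either contains $B_i$ or contains exactly one point of $T_i$, and the distance from any point to $T_i$ is attained. It follows that $\delta_i$ is a degree function; in (3), $w=1$ only for the ball $B_i$. Let $\delta_0$ be the degree function which is $1$ exactly on the balls and points containing $0$.

By Lemma \ref{key}, $\sum_k(-1)^{n-k}\delta_{P_k}-\delta_0-\dots-\delta_r$ vanishes at every point. By Lemma \ref{vanish} and \eqref{total}, $\mu-1-r=0$.
\end{proof}

If $\mu=1$, the linear part is invertible and it is classical that an analytic separatrix exists. We obtain a valuative Camacho--Sad theorem.

\begin{corollary}
Every isolated zero of a holomorphic vector field is the center of a L'H\^opital valuation on some invariant irreducible analytic germ of positive dimension.
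\end{corollary}

\section{Stokes lines and multivalued solutions}

In the rest of the paper $dX(0)=0$. Let $\varphi$ be a formal trajectory and $\gamma=\ord\varphi$. The variational equation $\theta\xi=t\,dX(\varphi)\xi$ has the solution $\varphi'$. Since operators over $\LL$ split, there is $T\in GL_n(\LL)$, with first column $\varphi'$, such that the substitution $\xi=Tz$ makes this equation upper triangular. Fix such a $T$, and let $b_0=0,b_1,\dots,b_{n-1}$ be the diagonal entries.

\begin{definition}
The \emph{exponents} of $\varphi$ are $\beta_j=\max(0,-\ord b_j)$, $1\le j\le n-1$.
\end{definition}

An exponent $\beta_j>0$ corresponds to a family of Stokes lines in the $t$-plane, separated by angles $\pi/\beta_j$.

Take any linear coordinates $x=(y,z)\in\C\times\C^{n-1}$ in which $\ord\varphi_y=\gamma$, and write $X=(X_y,X_z)$. The quotient of the variational equation by the solution $\varphi'$ is $\theta\zeta=tM\zeta$, where
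\begin{equation}\label{normal}
M=\partial_zX_z(\varphi)-\frac{\varphi_z'}{\varphi_y'}\,\partial_zX_y(\varphi),\qquad\ord M\ge\gamma>0 .
\end{equation}

\begin{lemma}\label{slopes}
Every exponent is less than $1$. If $\sum\beta_j\ge n-\frac32$, then $\ord\det M\le\frac12$.
\end{lemma}
\begin{proof}
We use the lattices of G\'erard and Levelt \cite{GL}. Let $\nabla=\theta-tM$, and let $v_1,\dots,v_{n-1}$ be the triangular basis of the quotient given by $T$. If $\beta_i>0$, the coefficient of $v_i$ in $\nabla^jv_i$ has order $-j\beta_i$. As $\nabla$ lowers orders by at most $\max(0,1-\gamma)$, we get $\beta_i<1$.

Let $\mathcal O=\{\ord\ge0\}$, $\Lambda_0=\mathcal O^{n-1}$ and $\Lambda_{j+1}=\Lambda_j+\nabla\Lambda_j$. Measure a quotient of lattices by the order of the determinant of the inclusion. The size $h$ of $\Lambda_1/\Lambda_0$ is the largest value of $-\ord$ on the minors of $tM$ of all sizes, including the empty minor $1$.

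The map $\nabla$ induces $\mathcal O$-linear surjections $\Lambda_j/\Lambda_{j-1}\to\Lambda_{j+1}/\Lambda_j$. So $\Lambda_j/\Lambda_0$ has size at most $jh$. Multiply the $v_i$ by a power of $t$ so that they lie in $\Lambda_0$. Then $\Lambda_j$ contains the vectors $\nabla^jv_i$ with $\beta_i>0$ and the vectors $v_i$ with $\beta_i=0$. Their determinant has order $-j\sum\beta_i+O(1)$. Hence $\sum\beta_i\le h$.

Minors of size at most $n-2$ have $-\ord\le n-2$. So $h\ge n-\frac32$ forces $n-1-\ord\det M\ge n-\frac32$.
\end{proof}

\begin{theorem}\label{stokes}
Suppose that the second jet of $X$ vanishes and that $X$ has a formal trajectory with
\begin{equation}\label{few}
\sum_j\max\bigl(0,\beta_j-\tfrac12\bigr)<1 .
\end{equation}
Then $X$ is not semicomplete on any neighbourhood of $0$.
\end{theorem}
\begin{proof}
From $\gamma+1=\ord X(\varphi)\ge3\gamma$ we get $0<\gamma\le\frac12$. Let $\varphi_1$ be a dominant component of $\varphi$. We shall construct a true solution whose first component behaves like $t^{-\gamma}$ during a full turn of $t$. The last step is the classical integration along progressive paths \cite{Wa}.

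\medskip\noindent{\bf a) Formal preparation.}
Multiply the columns of $T$ by suitable powers of $t$, so that the entries above the diagonal of the triangular system have positive order. Then multiply $T$ by a large power of $1/t$. This only adds constants to the $b_j$.

Let $S=T^{-1}$, let $X_N$ be the Taylor polynomial of $X$ of a large degree $N$, and let $\|\cdot\|$ denote the largest monomial in a vector or a matrix. Then the following have positive order:
\begin{equation}\label{small}
\begin{gathered}
\varphi,\qquad \|T\|/\|\varphi\|,\qquad t\|S\|\|T\|^2,\qquad t\|S\|\|\varphi\|^N,\\
S\bigl(tX_N(\varphi)-\theta\varphi\bigr),\qquad S\bigl(t\,dX_N(\varphi)T-\theta T\bigr)-\diag(b_j).
\end{gathered}
\end{equation}
These conditions are open. So we may replace $\varphi$, $T$ and the $b_j$ by close approximations in $\LL_0$.

\medskip\noindent{\bf b) From series to functions.}
Only finitely many logarithms $\ell_0,\dots,\ell_p$ now occur. Each non-zero series at hand is its dominant monomial times a power series in finitely many monomials $\m_i\prec1$.

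Give $\prod\ell_j^{r_j}$ the \emph{weight} $-\sum\varepsilon_jr_j$, where $1=\varepsilon_0\gg\varepsilon_1\gg\dots\gg\varepsilon_p>0$. We choose the $\varepsilon_j$ so that the $\m_i$ and the dominant monomials in \eqref{small} have positive weight. We also require the dominant monomial of $b_j$ to have negative weight if $b_j\succ1$, and positive weight if $b_j\prec1$.

Each series has finitely many terms of weight below any given bound, and $\theta$ does not lower weights. Discard the terms of very large weight from $\varphi,T,S,b_j$. These become finite sums, the expressions \eqref{small} have only terms of positive weight, and $ST-\mathrm{Id}$ has very large weight.

For a large real $R$ and a complex variable $s$, substitute
\[
\ell_0=Re^s,\qquad \ell_1=R^{\varepsilon_1}+s,\qquad \ell_{j+1}=R^{\varepsilon_{j+1}}+\log(\ell_j/R^{\varepsilon_j})\quad(j\ge1).
\]
Then $\theta$ becomes $d/ds$. A monomial of weight $\omega$ and order $\alpha$ becomes $R^{-\omega}e^{-\alpha s}(1+o(1))$ as $R\to\infty$, uniformly on compact sets. By \eqref{small} and Taylor's formula, the change $x=\varphi+Tz$ turns $dx/ds=Re^sX(x)$ into
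\begin{equation}\label{system}
\frac{dz_j}{ds}=b_j(s)z_j+G_j(s,z),\qquad 0\le j\le n-1,
\end{equation}
where $G\to0$ uniformly for $s$ in a compact set and $|z|\le2$. Each $b_j$ either stays bounded or satisfies
\[
b_j(s)=R^{\omega_j}c_je^{\beta_js}(1+o(1)),\qquad\omega_j>0,\ c_j\ne0 .
\]
Call $j$ \emph{fast} in the second case.

\medskip\noindent{\bf c) The domain.}
By \eqref{few} there is $0<\beta<\frac12$ such that the numbers $\kappa_j=\beta_j/\beta$ satisfy $\sum\max(0,\kappa_j-1)<2$. Fix $\rho$ with $\sin\pi\beta<\rho<1$. For $\vartheta\in\mathbb R$ put
\[
U=\{\,i\vartheta+\beta^{-1}\log w:\ |w-1|\le\rho\,\}.
\]
The values $w=e^{\pm i\pi\beta}\cos\pi\beta$ give two interior points $s_0$ and $s_0+2\pi i$ of $U$.

For fast $j$, let $h_j=\operatorname{Re}\int c_je^{\beta_js}ds$. Its gradient is an outward normal of $U$ at the boundary point $w=1+\rho e^{i\psi}$ exactly when
\begin{equation}\label{angle}
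N_j(\psi):=\psi+(\kappa_j-1)\arg w\equiv-\arg c_j-\beta_j\vartheta\pmod{2\pi}.
\end{equation}
Here $N_j$ is a circle map of degree one. As $d\arg w/d\psi<\frac12$, we have $N_j'>0$ everywhere if $\kappa_j\le1$.

If $\kappa_j>1$, the total decrease of $N_j$ is less than $(\kappa_j-1)\pi$, because that of $\arg w$ is less than $\pi$. So the $\vartheta$ for which \eqref{angle} has a solution with $N_j'\le0$ form a periodic set of density less than $(\kappa_j-1)/2$.

These densities add up to less than $1$. Fix $\vartheta$ outside all these sets. For each fast $j$, equation \eqref{angle} then has exactly one solution, and it is simple. Hence, for large $R$, there is exactly one point $p_j\in\partial U$ where the gradient of $H_j=R^{-\omega_j}\operatorname{Re}\int b_j\,ds$ is an outward normal.

Every $s\in U$ can be joined to $p_j$ by a path in $U$ along which $H_j$ increases. In the interior, follow the gradient. On the boundary, move in the direction of increase until the tangential derivative vanishes. At such a point either we are at $p_j$, or the gradient points inwards and we follow it again. The process ends, since by analyticity $H_j|_{\partial U}$ has finitely many critical points. The length of the path is at most the perimeter of $U$ plus $(\max H_j-\min H_j)/\min|\nabla H_j|$, which is bounded independently of $R$.

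\medskip\noindent{\bf d) The solution.}
For the indices which are not fast, take any $p_j\in U$. Consider the equations
\[
z_j(s)=\int_{p_j}^s\exp\Bigl(\int_\sigma^sb_j\Bigr)\,G_j(\sigma,z(\sigma))\,d\sigma
\]
for $z$ continuous on $U$, holomorphic inside, and with $|z|\le1$. The integrals do not depend on the path. On the paths of c), the exponential has modulus at most $1$ for fast $j$. It is bounded for the other $j$. By Cauchy's estimates for $G$, the right-hand side is a contraction for large $R$. Its fixed point solves \eqref{system}.

The corresponding $x(s)$ is a solution of $X$ in the time $t=Re^s$, as close to $0$ as we wish. Its first component is a constant multiple of $e^{-\gamma s}(1+o(1))$. A path in $U$ from $s_0$ to $s_0+2\pi i$ gives a closed path of time, whereas
\[
x_1(s_0+2\pi i)/x_1(s_0)\longrightarrow e^{-2\pi i\gamma}\ne1 .\qedhere
\]
\end{proof}

\section{The remaining trajectory}

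With three exponents, \eqref{few} may fail. We show that trajectories with very large exponents cannot account for the whole number given by Theorem \ref{count}.

\begin{theorem}\label{missing}
Let $n\ge2$ and $dX(0)=0$. The formal trajectories with $\sum\beta_j\ge n-\frac32$ lie in at most $\mu-2$ equivalence classes. Consequently $X$ has a formal trajectory with $\sum\beta_j<n-\frac32$.
\end{theorem}
\begin{proof}
Take finitely many inequivalent trajectories with $\sum\beta_j\ge n-\frac32$. Choose linear coordinates $(y,z)$ such that $\ord\varphi_y=\ord\varphi$ for each of them. By Lemma \ref{slopes}, each has $\ord\det M\le\frac12$. We compare them with the branches of the curve
\[
\Gamma=\{(x,\epsilon):X(x)=\epsilon Bx\}\subset(\C^{n+1},0)
\]
for a suitable constant matrix $B$.

This curve is finite of degree $\mu$ over the $\epsilon$-line and contains the axis $x=0$. Its other branches have parametrizations $x=x_i(\sigma)$, $\epsilon=\sigma^{d_i}$, with
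\begin{equation}\label{branches}
\textstyle\sum d_i\le\mu-1 .
\end{equation}

\medskip\noindent{\bf a) The matrix $B$.}
For each of our trajectories, with $\gamma=\ord\varphi$, consider the linear form $\lambda(v)=\det(v,\partial_zX(\varphi))$. By \eqref{normal}, $\det M=\lambda(\varphi')/\varphi_y'$, so $\ord\lambda\le\frac12$. For $B$ outside finitely many proper linear subspaces we have
\begin{equation}\label{B}
\ord(B\varphi)_y=\gamma,\qquad\ord\lambda(B\varphi)=\ord\lambda+\gamma .
\end{equation}

Let $X^{(m)}$ be the first non-zero homogeneous part of $X$, of degree $m\ge2$. We also require that $X^{(m)}(v)=Bv$ have a non-degenerate solution $v\ne0$. This is an open condition. It can be met: take $v$ with $X^{(m)}(v)\ne0$, set $Bv=X^{(m)}(v)$, and choose $B$ generically on a complement of $v$. By the implicit function theorem, $\Gamma$ then has a branch
\[
\Gamma_0:\qquad x=\sigma v+\cdots,\qquad\epsilon=\sigma^{m-1}.
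\]

\medskip\noindent{\bf b) A contraction.}
Fix one of the trajectories $\varphi$. Put $y=\varphi_y$ and
\[
\mathcal K=\{z\in\LL^{n-1}:\ \ord(z-\varphi_z)\ge\gamma+\tfrac12\}.
\]
Let $p(z)$ be either of the two slopes
\[
\frac{dz}{dy}=\frac{z'}{y'}\qquad\text{or}\qquad\frac{(Bx)_z}{(Bx)_y},\quad x=(y,z).
\]
In both cases $\ord p\ge0$ on $\mathcal K$, and $\ord(p(z)-p(\tilde z))\ge\ord(z-\tilde z)-\gamma$. Put
\[
E(z)=X_z(y,z)-p(z)X_y(y,z),\qquad M(z)=\partial_zX_z(y,z)-p(z)\,\partial_zX_y(y,z).
\]
We have $\ord\det M(\varphi_z)\le\frac12$, by hypothesis for the first slope and by \eqref{B} for the second. Any two values of $M(z)$ on $\mathcal K$ differ by order at least $\gamma+\frac12$. So $\ord M(z_*)^{-1}\ge-\frac12$ for every $z_*\in\mathcal K$.

Since $dX(0)=0$, we have $\ord X(y,z)\ge\min(\gamma+1,2\gamma+\frac12)$ on $\mathcal K$. These estimates and Taylor's formula give
\[
\ord\bigl(E(z)-E(\tilde z)-M(z_*)(z-\tilde z)\bigr)\ge\ord(z-\tilde z)+\tfrac12+\min(\gamma,\tfrac12).
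\]
Moreover $\ord E(\varphi_z)\ge\gamma+1$. Therefore
\begin{equation}\label{newton}
z\longmapsto z-M(z_*)^{-1}E(z)
\end{equation}
is a contraction of $\mathcal K$. Its iterates converge to the unique zero of $E$ in $\mathcal K$.

\medskip\noindent{\bf c) The branch attached to $\varphi$.}
The second slope gives a point $x_*=(y,z_*)$, with $z_*\in\mathcal K$, such that $X(x_*)=\epsilon_*Bx_*$ for some $\epsilon_*\in\LL$. Apply $\lambda$ to this equation. As $\lambda$ kills the columns of $\partial_zX(\varphi)$, Taylor's formula gives
\[
\ord\lambda(X(x_*))\ge\ord\lambda+\min(\gamma+1,\,2\gamma+1).
\]
By \eqref{B}, $\ord\lambda(Bx_*)=\ord\lambda+\gamma$. Thus
\begin{equation}\label{eps}
\ord\epsilon_*\ge1 .
\end{equation}
The point $(x_*,\epsilon_*)$ lies on $\Gamma$ and $x_*\ne0$. So it equals $(x_i(\sigma_*),\sigma_*^{d_i})$ for some branch and some $\sigma_*\in\LL^+$.

This branch is not $\Gamma_0$. Otherwise \eqref{eps} would give $(m-1)\gamma\ge1$. But the entries of $M$ have order at least $(m-1)\gamma$, while $\ord\det M\le\frac12$.

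\medskip\noindent{\bf d) The $i$-th branch is attached to at most $d_i$ classes.}
Write $x_i(\sigma)=(y(\sigma),z(\sigma))$. In the field $\C((\sigma))$, iterate \eqref{newton} for the slope $dz/dy$, taking $z(\sigma)$ both as $z_*$ and as starting point. The resulting sequence depends only on the branch.

The substitution $\sigma\mapsto\sigma_*$ carries it to the iteration in $\mathcal K$, which converges to $\varphi_z$. So it converges in $\C((\sigma))^{n-1}$ to some $\hat z(\sigma)$, and $\varphi=(y(\sigma_*),\hat z(\sigma_*))$. Consequently
\begin{equation}\label{curve}
\sigma_*'=g(\sigma_*),\qquad g(\sigma)=\frac{X_y(y(\sigma),\hat z(\sigma))}{dy/d\sigma}=c\,\sigma^{k+1}+\cdots,\quad c\ne0,
\end{equation}
where $g$ depends only on the branch. Comparing orders gives $k\ge1$ and $\ord\sigma_*=1/k$. By \eqref{eps}, $k\le d_i$.

It remains to see that \eqref{curve} has at most $k$ non-zero solutions in $\LL^+$, up to translation. For any such solution, $(\sigma_*^{-k})'+kc$ has positive order. So $\sigma_*\in c_0t^{-1/k}(1+\LL^+)$, where $c_0^k=-1/(kc)$.

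Let $\sigma_1\ne\sigma_2$ be solutions with the same $c_0$. The termwise integral $\int_{\sigma_1}^{\sigma_2}d\sigma/g(\sigma)$ is defined in $\LL$. It is $\sim(\sigma_2-\sigma_1)/\sigma_1'$, and its derivative is zero. Hence $\sigma_2-\sigma_1\sim c_1\sigma_1'$ for a constant $c_1\neq0$. Then $\sigma_2-\sigma_1(t+c_1)\prec\sigma_1'$, and the same argument applied to this pair forces $\sigma_2=\sigma_1(t+c_1)$.

\medskip
By c), d) and \eqref{branches}, we started with at most $\mu-2$ trajectories. The last assertion follows from Theorem \ref{count}.
\end{proof}

\begin{theorem}\label{ghys}
Let $X$ be a semicomplete holomorphic vector field on a complex manifold of dimension $n\le4$. Then the second jet of $X$ is non-zero at every isolated zero. In particular, this holds for every holomorphic vector field on a compact complex manifold of dimension at most four.
\end{theorem}
\begin{proof}
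Suppose that the second jet vanishes. Then $\mu\ge2$, and formal trajectories exist by Theorem \ref{count}. By Theorem \ref{stokes}, each of them satisfies $\sum\max(0,\beta_j-\frac12)\ge1$. By Lemma \ref{slopes} every term of this sum is less than $\frac12$, so at least three terms are positive. There are only $n-1$ exponents. Hence $n=4$, and every formal trajectory has $\beta_1+\beta_2+\beta_3\ge\frac52$. This contradicts Theorem \ref{missing}.
\end{proof}

\begin{remark*}
Theorems \ref{count}, \ref{stokes} and \ref{missing} hold in every dimension. They show that in any counterexample to Ghys's conjecture there are formal trajectories, and that each has at least three exponents greater than $\frac12$. For $n\ge5$ the bound $\sum\beta_j<n-\frac32$ no longer implies \eqref{few}.
\end{remark*}

\begin{thebibliography}{GML}
\bibitem[ADH]{ADH} M. Aschenbrenner, L. van den Dries and J. van der Hoeven, \emph{Asymptotic Differential Algebra and Model Theory of Transseries}, Ann. of Math. Stud. 195, Princeton Univ. Press, 2017.
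\bibitem[CS]{CS} C. Camacho and P. Sad, \emph{Invariant varieties through singularities of holomorphic vector fields}, Ann. of Math. 115 (1982), 579--595.
\bibitem[Ca]{Ca} J. Cano, \emph{An extension of the Newton--Puiseux polygon construction to give solutions of Pfaffian forms}, Ann. Inst. Fourier 43 (1993), 125--142.
\bibitem[F]{F} P. Fortuny Ayuso, \emph{The valuative theory of foliations}, arXiv:math/0103123.
\bibitem[Ga]{Ga} T. Gaffney, \emph{Multiplicities and equisingularity of ICIS germs}, Invent. Math. 123 (1996), 209--220.
\bibitem[GL]{GL} R. G\'erard and A. H. M. Levelt, \emph{Invariants mesurant l'irr\'egularit\'e en un point singulier des syst\`emes d'\'equations diff\'erentielles lin\'eaires}, Ann. Inst. Fourier 23 (1973), 157--195.
\bibitem[GML]{GML} X. G\'omez-Mont and I. Luengo, \emph{Germs of holomorphic vector fields in $\C^3$ without a separatrix}, Invent. Math. 109 (1992), 211--219.
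\bibitem[vdH]{vdH} J. van der Hoeven, \emph{Transseries and Real Differential Algebra}, Lecture Notes in Math. 1888, Springer, 2006.
\bibitem[Lo]{Lo} E. Looijenga, \emph{Isolated Singular Points on Complete Intersections}, London Math. Soc. Lecture Note Ser. 77, Cambridge Univ. Press, 1984.
\bibitem[Re]{Re} J. C. Rebelo, \emph{Singularit\'es des flots holomorphes}, Ann. Inst. Fourier 46 (1996), 411--428.
\bibitem[RR1]{RR1} J. C. Rebelo and H. Reis, \emph{$2$-dimensional Lie algebras and separatrices for vector fields on $(\C^3,0)$}, arXiv:1410.3527.
\bibitem[RR2]{RR2} J. C. Rebelo and H. Reis, \emph{Global dynamics and perspectives on singularities of holomorphic foliations}, arXiv:2301.05534.
\bibitem[Ro]{Ro} M. Rosenlicht, \emph{Differential valuations}, Pacific J. Math. 86 (1980), 301--319.
\bibitem[Se]{Se} A. Seidenberg, \emph{Abstract differential algebra and the analytic case}, Proc. Amer. Math. Soc. 9 (1958), 159--164; II, ibid. 23 (1969), 689--691.
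\bibitem[Wa]{Wa} W. Wasow, \emph{Asymptotic Expansions for Ordinary Differential Equations}, Interscience, 1965.
\end{thebibliography}
\end{document}
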